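\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\newtheorem*{construction*}{Construction}

\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\M{\mathcal{M}}
\def\E{\mathcal{E}}
\def\V{\mathcal{V}}
\def\X{\widetilde{X}}

\title{On smooth limits of Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{We work over $\mathbb{C}$. A surface in a threefold means a prime divisor.}

\begin{document}

\begin{abstract}
We prove that every smooth limit of Fano threefolds of Picard rank $1$ is Fano, without assuming that the limit is K\"ahler.
\end{abstract}

\maketitle

Let $\mathcal{X}\to\mathbb{D}$ be a proper holomorphic submersion over a disc whose fibres $X_t$, for $t\ne 0$, are Fano manifolds of Picard rank one.
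Its central fibre $X$ is called a \emph{smooth limit}, or a \emph{global deformation}, of these manifolds.
Then $X$ is Moishezon, $\mathrm{Pic}(X)\cong\mathbb{Z}$, and $-K_X$ is big.
If $X$ is K\"ahler, it is projective and hence Fano.
However, the three properties just listed do not force $X$ to be K\"ahler.

\begin{example*}[{\cite{Kollar}}]
Blow up $\P^3$ along a smooth curve of bidegree $(3,4)$ on a smooth quadric.
The transform of the quadric has normal bundle $\O(-1,-2)$, so it can be contracted to a curve $C$ in a smooth Moishezon threefold $Y$.
We have $\mathrm{Pic}(Y)=\mathbb{Z}H$, $-K_Y\sim 2H$ and $H^3=2$, just as for a quartic double solid.
But $H\cdot C=-1$.
\end{example*}

This leads to the following question.

\begin{problem*}[{\cite[Question 1.3]{Dorsch}}]
Is a smooth limit of Fano manifolds of Picard rank one again Fano?
\end{problem*}

The answer is positive for projective spaces by Siu \cite{Siu}, and for quadrics by Hwang \cite{Hwang}.
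In dimension three there are $17$ families to consider.
Besides $\P^3$ and the quadric, a positive answer was obtained by Koll\'ar for the quintic del Pezzo threefold \cite{Kollar}, by Nakamura for cubics \cite{Nakamura}, and by Dorsch for quartic double solids and intersections of two quadrics \cite{Dorsch}.
As far as we know, the other $11$ cases were open: the double Veronese cone and all ten families of index one.
Smooth limits of canonically polarized threefolds were recently shown to be projective by Li \cite{Li}.

We solve the Problem in dimension three.

\begin{theorem*}
Let $\mathcal{X}\to B$ be a smooth proper morphism to a connected complex space.
If one fibre is a Fano threefold of Picard rank one, then so is every fibre.
\end{theorem*}

Any two points of $B$ are joined by a chain of discs, so we may take $B=\mathbb{D}$.
Sections of a very ample multiple of $-K$ on a Fano fibre extend to $\mathcal{X}$, and they embed all fibres outside a discrete subset of $\mathbb{D}$.
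Hence we are in the situation of the first paragraph.
By Ehresmann's theorem and the Hodge decomposition on $X$, we have $H^i(\O_X)=H^0(\Omega^i_X)=0$ for $i>0$, and $h^{1,2}(X)=h^{1,2}(X_t)$.
After shrinking $\mathbb{D}$, the big generator $H$ of $\mathrm{Pic}(X)$ extends to $\mathcal{X}$; see \cite[\S 3]{Dorsch}.
Write $-K_X\sim IH$ and $d=H^3$.
The invariants of $X_t$ are as follows \cite{IP}, and $h^0(X,H)\geqslant h^0(X_t,H)$.

\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c||c|c|c|c|c|c|c|}
\hline
$(d,I)$ & $(1,4)$ & $(2,3)$ & $(1,2)$ & $(2,2)$ & $(3,2)$ & $(4,2)$ & $(5,2)$\\
\hline
$h^0(X_t,H)$ & $4$ & $5$ & $3$ & $4$ & $5$ & $6$ & $7$\\
\hline
$k$ & & $2$ & $6$ & $4$ & $3$ & & \\
\hline
\end{tabular}

\medskip

\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|}
\hline
$d$ (for $I=1$) & $2$ & $4$ & $6$ & $8$ & $10$ & $12$ & $14$ & $16$ & $18$ & $22$\\
\hline
$h^0(X_t,H)$ & $4$ & $5$ & $6$ & $7$ & $8$ & $9$ & $10$ & $11$ & $12$ & $14$\\
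\hline
$h^{1,2}$ & $52$ & $30$ & $20$ & $14$ & $10$ & $7$ & $5$ & $3$ & $2$ & $0$\\
\hline
$k$ & $6$ & $4$ & $3$ & $2$ & $2$ & & & & & \\
\hline
\end{tabular}
\end{center}

\noindent
An entry $k$ means that the section ring of $(X_t,H)$ is $A/(G)$, where $A$ is a graded ring generated in degrees less than $k$, and $G$ is a non-zero-divisor of degree $k$.

The proof runs in the following order.
\begin{enumerate}
\item If $H$ is nef, then it is ample.
\item If $X_t$ is a weighted hypersurface, we specialize its normal sequence to $X$ and show that $H$ is nef. For quartics this step assumes $h^0(X,H)=5$.
\item We describe subsystems of $|H|$ of dimension at least $5$.
\item For $I=1$ and $d\geqslant 12$, a curve with $H\cdot C<0$ makes $h^{1,2}(X)$ too small.
\item For $I=1$ and $4\leqslant d\leqslant 10$, we combine (2) and (3).
\end{enumerate}
Step (1) follows \cite{Dorsch}.
Step (2) uses ideas from the theory of extensions of projective varieties and of vector fields of negative weight \cite{Lvovsky,Wahl}.
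In step (3) we run the minimal model program as in \cite{Mella,AT}.
Bounding $h^{1,2}$ to exclude a case is the method of \cite{Nakamura,Dorsch}; the same invariant is used for Sarkisov links in \cite{CKMS}.
The projection from a plane in step (4) is analogous to the links in \cite{Takagi}.

Put $\O(w)=\O_X(wH)$.
Fix a modification $\nu\colon\X\to X$ with $\X$ smooth and projective; we blow $\X$ up further whenever convenient.
Let $E_i$ be the $\nu$-exceptional surfaces, and let $\Sigma\subset X$ be the union of their images.
A divisor $G$ on $\X$ has \emph{degree} $w$ if $\nu_*G\sim wH$.
Since $H$ is big, an effective divisor has positive degree unless it is $\nu$-exceptional.
Hence divisors that move have positive degree, and \emph{every member of $|H|$ is a prime divisor} \cite{Kollar}.
Note also that a $\nu$-exceptional divisor that is $\mathbb{Q}$-linearly equivalent to an effective one is itself effective.

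For a linear system $\M\subset|H|$ of dimension $n\geqslant 2$, we write
$$
\nu^*\M=\widetilde{\M}+\sum m_iE_i,\qquad K_{\X}\sim\nu^*K_X+\sum a_iE_i,
$$
where $\widetilde{\M}$ is free of class $M$.
It defines a map $\varphi\colon X\dashrightarrow T\subset\P^n$ and a surjective morphism $\psi\colon\X\to T$.
We call $\M$ \emph{full} if $\widetilde{\M}=|M|$. For instance, $|H|$ is full.

\begin{lemma*}
The following assertions hold.
\begin{itemize}
\item[$(\mathrm{A})$] Only finitely many curves $C\subset X$ satisfy $H\cdot C\leqslant 0$.
\item[$(\mathrm{B})$] $H^1(\O(-j))=0$ for $j\geqslant 0$, and $H^0(\O_D(-j))=0$ for $j>0$ and every surface $D\subset X$.
\item[$(\mathrm{C})$] A net in $|H|$ defines a dominant map to $\P^2$. A subsystem of $|wH|$ of dimension at least $w^2+2$ defines a generically finite map.
\item[$(\mathrm{D})$] For every surface $D\subset X$, the span of $\varphi(D)$ has dimension at least $n-1$.
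\item[$(\mathrm{E})$] $T$ lies on no quadric of rank at most $4$. In particular, it lies on no variety of minimal degree and codimension at least $2$.
\end{itemize}
\end{lemma*}

\begin{proof}
A very ample system on $\X$ gives a subsystem of some $|wH|$ that embeds $X\setminus\Sigma$.
This proves (A) and the second half of (B).
Restricting to a member of $|H|$, we get $H^1(\O(-j-1))\subset H^1(\O(-j))$ for $j\geqslant 0$, which gives the first half.

If a subsystem of $|wH|$ maps $X$ to a curve, then its dimension is at most $w$, because its members have at most $w$ components.
Suppose that the image is a surface.
Let $Z$ be its resolution, let $L$ be the hyperplane class on $Z$, and let $\rho\colon\X\to Z$ be the induced morphism.
We have $q(Z)=p_g(Z)=0$, so $\mathrm{Pic}(Z)$ is unimodular modulo torsion.
Thus there is a divisor $\lambda$ on $Z$ with $\lambda\cdot G=\deg\rho^*G$ for all $G$.
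It is nef, and it is positive on divisors that move.
The map $\rho^*\Omega^2_Z\to\Omega^2_{\X}$ gives a non-zero map $\O(\lambda\cdot K_Z)\to\Omega_X^2$, so $\lambda\cdot K_Z<0$.
By Riemann--Roch, $\lambda$ moves, and so $\lambda^2\geqslant 1$.
The Hodge index theorem gives $L^2\leqslant(\lambda\cdot L)^2\leqslant w^2$.
Hence the system has dimension at most $w^2+1$, which proves (C).

At most one member of $|H|$ contains $D$, which gives (D).
A quadric as in (E) would give a non-trivial relation $x_0x_1=x_2x_3$ between sections with prime zero divisors, which is impossible.
Finally, the varieties of minimal degree in (E) are cut out by $2\times 2$ minors of a matrix of linear forms.
\end{proof}

\begin{lemma*}
If $H$ is nef, then it is ample.
\end{lemma*}

\begin{proof}
The section ring of $H$ is that of $K_{\X}+(I+1)\nu^*H$, so it is finitely generated \cite{BCHM}.
Therefore $H$ is semiample \cite[Theorem 2.3.15]{Lazarsfeld}.
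By (A), the resulting birational morphism $\eta\colon X\to Y$ contracts only finitely many curves.
The Kawamata--Viehweg theorem gives $H^i(\O(m))=0$ for $i>0$ and $m\geqslant 0$, so $R^1\eta_*\O_X=0$.
Hence any contracted curve $C$ is isomorphic to $\P^1$, and $\chi(N_{C/\mathcal{X}})=1$.
So $C$ moves in $\mathcal{X}$, through curves that lie in fibres and have $H$-degree zero.
This contradicts (A) and the ampleness of $H$ on $X_t$.
\end{proof}

From now on we assume that \emph{there is a curve $C\subset X$ with $H\cdot C<0$}, and we seek a contradiction.
Every section of $\O(w)$ with $w>0$ vanishes on $C$.

\begin{construction*}
Let $\widehat{X}\to X$ be the $\mathbb{C}^*$-bundle on which sections of $\O(w)$ are homogeneous functions of degree $w$.
The invariant vector fields on $\widehat{X}$ form a vector bundle $\E$ on $X$ of rank $4$ with determinant $\O(I)$.
A section $x$ of degree $w$ gives a map $dx\colon\E\to\O(w)$, which sends the nowhere vanishing Euler field to $wx$.
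The differentials of four algebraically independent sections are generically independent.
If $I=4$, then (C) gives an injection $\E\to\O(1)^4$.
It is an isomorphism because the determinants agree, yet it kills the Euler field along $C$. So $I\ne 4$.

Suppose that the table has an entry $k$.
Then $\widehat{X}_t$ is a smooth Cartier divisor in the punctured cone $\mathrm{Spec}\,A\setminus\{0\}$, and its normal sequence is an extension of $\O_{X_t}(k)$ by $\E_t$.
A splitting would give a derivation $A\to A/(G)$ of degree $-k$ that sends $G$ to $1$.
But such a derivation kills all generators of $A$.
Thus $H^1(\E_t(-k))\ne 0$, and by semicontinuity there is a \emph{non-split} extension
\begin{equation}
\label{equation:extension}\tag{$\bigstar$}
0\longrightarrow\E\longrightarrow\V\longrightarrow\O(k)\longrightarrow 0
\end{equation}
on $X$.
By (B), if $x$ has degree $0<w<k$, then $dx$ extends uniquely to a map $\V\to\O(w)$, which we also denote by $dx$.

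Let $x_i$ be sections of degrees $0<w_i<k$.
Comparing determinants and evaluating on the Euler field along $C$, as above, we see that
\begin{equation}
\label{equation:five}\tag{$\dagger$}
dx_0,\ldots,dx_4\ \text{are dependent on}\ \V\ \text{if}\ w_0+\cdots+w_4=I+k.
\end{equation}
Next, let $P(x)=0$ be a homogeneous relation of degree $e\leqslant k$ without linear terms. Then
\begin{equation}
\label{equation:relation}\tag{$\ddagger$}
\sum\frac{\partial P}{\partial x_i}\,dx_i=0\quad\text{on}\ \V.
\end{equation}
Indeed, this map vanishes on $\E$, so it comes from a map $\O(k)\to\O(e)$.
The latter is zero or surjective, and it vanishes along $C$.
\end{construction*}

\begin{lemma*}[on vector fields]
Consider a set of sections of positive degrees less than $k$.
Assume that it contains four algebraically independent sections, and three linearly independent sections of degree $1$.
Let $\sigma\colon\O(s)\to\V$ be a saturated subsheaf killed by all their differentials.
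Then the composition $\O(s)\to\O(k)$ is given by a non-constant section $f$.
If $p$ is a prime factor of $f$ and $D=\{p=0\}$, then $\theta=\sigma\vert_D$ is a non-zero section of $\E(-s)\vert_D$. Moreover:
\begin{itemize}
\item if $s\geqslant 2$, then $dp(\theta)\ne 0$ and $s\leqslant\deg p\leqslant k-s$;
\item if $s=1$ and $dp(\theta)=0$, then $H\cdot\ell=1$ for every moving component $\ell$ of a general member of a pencil cut out on $D$ by two of the given sections of degree $1$.
\end{itemize}
\end{lemma*}

\begin{proof}
We have $f\ne 0$ because the differentials have no common kernel in $\E$.
It is non-constant because \eqref{equation:extension} does not split.
Since $\sigma$ is saturated, $\theta\ne 0$.

Suppose that $s\geqslant 1$ and $dp(\theta)=0$.
By (D), two of the given sections $x,x'$ of degree $1$ are independent on $D$.
Let $\ell$ be a moving component of a general member of their pencil.
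Since $\theta$ kills $p$, $x$ and $x'$, it is tangent to the preimage of $\ell$ in $\widehat{X}$.
So it lifts to the normalization of this preimage \cite{Seidenberg}, which is a $\mathbb{C}^*$-bundle over the normalization $\ell'$ of $\ell$.
Take a local coordinate $u$ on $\ell'$ and a fibre coordinate $z$, and write $x=z\xi(u)$.
A field $\alpha(u)\partial_u+\beta(u)z\partial_z$ kills $x$ if and only if $\beta=-\alpha\xi'/\xi$.
Hence $\theta$ gives a non-zero map $\O(s)\vert_{\ell'}\to T_{\ell'}$ that vanishes at the zeros of $x$.
Such zeros exist, because $H\cdot\ell\geqslant 1$ by (A).
Thus $sH\cdot\ell\leqslant 1$.

It remains to observe that $dp(\theta)\in H^0(\O_D(\deg p-s))$ and to apply (B).
\end{proof}

\begin{corollary*}
One has $\dim|H|\geqslant 5$, $I\leqslant 2$ and $d\geqslant 4$.
\end{corollary*}

\begin{proof}
Suppose that $(d,I)$ is $(1,2)$, $(2,2)$ or $(2,1)$.
In the first case $h^0(\O(2))\geqslant 7$.
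So (C) provides algebraically independent sections of degrees $1,1,1,2$ in the first case, and of degrees $1,1,1,1$ in the other two.
In each case the degrees add up to $I+k/2$.
Therefore the common kernel of their differentials on $\V$ is $\O(s)$ with $s\geqslant k/2\geqslant 2$.
The last lemma gives a section $p$ of degree $k/2$ with $dp(\sigma)\ne 0$, contrary to \eqref{equation:five}.

Suppose now that $(d,I)$ is $(2,3)$ or $(3,2)$, or that $(d,I)=(4,1)$ and $h^0(\O(1))=5$.
Then $I+k=5$.
Take linearly independent sections $x_0,\ldots,x_4$ of degree $1$.
By (C) and \eqref{equation:five}, the map $\V\to\O(1)^5$ has kernel $\sigma\colon\O(s)\to\V$.
The maximal minors of $\V/\O(s)\to\O(1)^5$ give sections $l_i$ of degree $s-1$, not all zero, such that $\sum l_idx_i=0$.
Evaluating on the Euler field, we get $\sum l_ix_i=0$, so $s\geqslant 2$.
The last lemma now forces $k=4$ and $s=\deg p=2$, and gives $dp(\theta)\ne 0$.

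So $(d,I)=(4,1)$, and the $l_i$ are linear forms in $x_0,\ldots,x_4$.
Write $\sum l_idx_i=dQ+\omega$, where $Q$ is a quadratic form and the matrix of $\omega$ is skew-symmetric.
Then $Q$ vanishes on the cone over $T$, and hence so does $\omega$.
The constant $2$-form $d\omega$ vanishes on a hyperplane, so $\omega=x\,dx'-x'dx$ for linear forms $x$ and $x'$.
As $T$ spans $\P^4$, this gives $\omega=0$.
Thus $T$ is a quadric, which is smooth by (E).

The Jacobian divisor of $\varphi$ lies in $|2H|$ and contains $D$, so it equals $D$.
At a general point of $D$, the kernel of $d\varphi$ is therefore spanned by $\theta$, which is transversal to $D$.
So $\varphi$ contracts no surface and is ramified exactly along $D$.
The sections $x_i$ extend to $\mathcal{X}$, and transversal intersection points persist in nearby fibres, so $2\deg\varphi\leqslant H^3=4$.
Hence the Stein factorization of $\psi$ is a double cover $y^2=P(x)$ of $T$.
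The zero divisor of $y$ on $X$ is $D$, so we may take $y=p$, and $P$ is a quartic.
Applying \eqref{equation:relation} to $p^2-P$, we obtain $dp(\sigma)=0$, a contradiction.
\end{proof}

Let $\M\subset|H|$ be a full system of dimension $n\geqslant 5$.
By (C), $M$ is big.
Two general members of $|M|$ meet in a smooth curve of genus $\gamma$, where $2\gamma-2=(K_{\X}+2M)\cdot M^2$.
Since $\X$ and a general member of $|M|$ are regular, $|M|$ restricts to complete systems on this member and on this curve.
In particular, if the section ring of the member or of the curve is generated in degree $1$, then so is that of $M$, and the relations lift.
If $\gamma=0$, then $T$ has minimal degree, which is excluded by (E).
By Riemann--Roch and the Kawamata--Viehweg theorem,
\begin{equation}
\label{equation:genus}\tag{$\spadesuit$}
h^0(K_{\X}+2M)=\gamma\geqslant 1\quad\text{if}\quad h^0(K_{\X}+M)=0.
\end{equation}
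If $I=2$, then $K_{\X}+M$ has negative degree, so $K_{\X}+2M\sim\sum(a_i-2m_i)E_i$ is effective.
But the exceptional surface of the blow up of $C$ has $a_i=1$ and $m_i\geqslant 1$ (cf. \cite[Theorem 5.3.12]{Kollar}).

It follows that $I=1$, and $K_{\X}+M\sim\sum(a_i-m_i)E_i$.
We say that $\M$ is \emph{canonical} if $m_i\leqslant a_i$ for all $i$, that is, if the pair $(X,\M)$ is canonical.

To estimate $h^{1,2}(X)$, put $w(Y)=\dim W_3H^3(Y_{\mathrm{reg}},\mathbb{Q})$ for a normal quasi-projective threefold $Y$.
By \cite{Deligne}, this space is the quotient of $H^3$ of a smooth compactification of $Y_{\mathrm{reg}}$ by the Gysin images of $H^1$ of the resolved surfaces at infinity.
So, for a dense open subset $U\subset Y_{\mathrm{reg}}$, we have
\begin{equation}
\label{equation:weight}\tag{$\diamondsuit$}
w(U)\leqslant w(Y)\leqslant w(U)+2\sum q(D),
\end{equation}
where $D$ runs over the surfaces in $Y\setminus U$, and $q(D)$ is the irregularity of a smooth projective model.
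The map $H^3(X)\to H^3(X\setminus\Sigma)$ is injective and factors through $H^3(\X)$.
Hence, for any birational map $X\dashrightarrow Y$, we get
\begin{equation}
\label{equation:hodge}\tag{$\heartsuit$}
2h^{1,2}(X)\leqslant w(Y)+2\sum q(D),
\end{equation}
where now $D$ runs over the contracted surfaces of $X$.

\begin{proposition*}
Let $\M\subset|H|$ be a full non-canonical system of dimension $n\geqslant 5$.
Then one of the following holds.
\begin{itemize}
\item[$(\mathrm{I})$] $n\leqslant 7$ and $h^{1,2}(X)\leqslant 2$.
\item[$(\mathrm{II})$] $n\leqslant 6$, the map $\varphi$ is birational, and $T$ is normal with ideal generated by quadrics.
Exactly one surface $D\subset X$ is contracted by $\varphi$.
It belongs to $|H|$, and its transform $\widetilde{D}$ is a component of a member of $|K_{\X}+2M|$.
Its image is a curve $\Gamma\not\subset\mathrm{Sing}(T)$, and as a valuation $D$ is the exceptional divisor of the blow up of $\Gamma$.
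Finally, $h^{1,2}(X)\leqslant 2+g(\Gamma)$, where $g$ is the geometric genus.
\end{itemize}
\end{proposition*}

\begin{proof}
No multiple of $K_{\X}+M$ is effective.
So \eqref{equation:genus} applies, and $K_{\X}+M$ is not pseudo-effective \cite{BCHM}.
We run a $K_{\X}$-minimal model program in two stages.

In the first stage, we contract or flip $K$-negative extremal rays on which $M$ is trivial, for as long as possible.
We get a terminal $\mathbb{Q}$-factorial threefold $X_1$, on which the transform $M_1$ of $M$ is free, and $K_{X_1}+6M_1$ is nef by the bound on lengths of extremal rays.
A surface of $X$ contracted at this stage is contracted by $\varphi$, and it is a fixed component of $|K_{\X}+2M|$.

In the second stage, we continue with scaling of $M_1$.
The ray contracted on $X_j$ is trivial for $K_{X_j}+t_jM_j$, where $t_j>1$ and the $t_j$ do not increase.
Thus the transforms $(X_j,\M_j)$ of the pair $(\X,|M|)$ are terminal.
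By \cite[Lemma 1.22]{Alexeev}, the base locus of $\M_j$ consists of finitely many smooth points of $X_j$, and a general member $S_j$ is smooth and avoids $\mathrm{Sing}(X_j)$.
So $M_j$ is Cartier and nef.
In particular there are no flips, since $M_{j+1}$ would be negative on a flipped curve.
No surface is contracted to a curve, since $K_{X_j}+M_j$ would be non-negative on a general fibre.

Suppose that a surface $E\subset X_j$ is contracted to a point.
The curve $S_j\cap E$ is reduced, connected and contractible in $S_j$, and all its components are $K_{S_j}$-negative.
Hence it is a single $(-1)$-curve.
Therefore $E$ is rational, and
$$
t_j=1+\frac{1}{b},\qquad h^0(E,M_j)\leqslant b+2,\qquad\text{where}\ b=M_j^2\cdot E.
$$
The program ends with a Mori fibre space $X'\to Z$ such that $K_{X'}+\mu M'$ is trivial over $Z$, where $\mu>1$.
Resolutions of $Z$ have irregularity zero.

Suppose that $\dim Z=1$.
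A general fibre, polarized by $M'$, is a plane, a quadric or a Veronese surface.
By (D) it is a Veronese surface, so $\mu=3/2$ and $n\leqslant 6$.
Every fibre is irreducible, and it is reduced because the conic bundle $S'\to Z$ on a general member $S'$ of $\M'$ has no multiple fibres.
It has degree $4$ and carries at least $6$ sections of $M'$, so it is a surface of minimal degree \cite{Fujita}, and hence rational.
The union of all but finitely many fibres is open in $\P^2\times\P^1$, so \eqref{equation:weight} gives $w(X')=0$.

If $\dim Z=2$, then $\mu=2$, and $X'$ is a $\P^1$-bundle over the complement of a finite subset of $Z$.
All fibres are curves, so again $w(X')=0$.

\smallskip

\emph{Suppose that $\gamma\geqslant 2$.}
The divisor $K_{\X}+2M$ moves and has degree $1$, so its fixed part is $\nu$-exceptional.
Thus the first stage contracts no surface of $X$, and \eqref{equation:hodge} gives $2h^{1,2}(X)\leqslant w(X')$.
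If $\dim Z=1$, we get (I).
If $\dim Z=2$, then $|K_{\X}+2M|$ does not define a generically finite map, so $\gamma\leqslant 3$ by (C).
A general member of its moving part maps to a surface of degree at most $2\gamma-2\leqslant 4$ in $T$.
So $n\leqslant 6$ by (D), and we get (I) again.

Let $Z$ be a point.
The divisor $K_{\X}+\mu M$ has degree $\mu-1>0$, and it becomes $\mathbb{Q}$-linearly trivial after the steps with $t_j>\mu$.
Hence one of these steps contracts a surface $E$ of $X$.
By (D), we have $n\leqslant b+2$, so $b\geqslant 3$ and $1<\mu<1+1/b\leqslant 4/3$.
For $1<\mu<4/3$, the classification in \cite{CF,Sano} says that $(X',M')$ is either $(\P(1,1,1,2),\O(4))$, or a sextic in $\P(1,1,2,3,u)$ polarized by $\O(u)$, where $u\in\{4,5,6\}$.
In particular $\mu\geqslant 7/6$, so $b\leqslant 5$ and $n\leqslant 7$.

We have $w(\P(1,1,1,2))=0$.
The sextic has equation $zh=f_6$, where $z$ is the coordinate of weight $u$, the surface $\{f_6=0\}\subset\P(1,1,2,3)$ is a smooth del Pezzo surface of degree $1$, and $h\ne 0$ because $X'$ is terminal.
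The subset $\{h\ne 0\}$ is isomorphic to an open subset of $\P(1,1,2,3)$.
Its complement is empty, or is a cone over a curve in $|-K|$ or $|-2K|$ on this surface.
The genera of the components of such a curve add up to at most $2$.
So $w(X')\leqslant 4$ by \eqref{equation:weight}, and (I) holds.

\smallskip

\emph{Suppose that $\gamma=1$.}
Since $K_{\X}+2M$ is effective, $\mu\leqslant 2$.
So all $t_j\leqslant 2$, and $K_{X_1}+2M_1$ is nef, hence semiample.
It is effective and its product with $M_1^2$ is zero, so $K_{X_1}+2M_1\sim 0$ and $\mu=2$.
Thus the unique member of $|K_{\X}+2M|$ is the relative canonical divisor over $X_1$.
It has degree $1$.
So the first stage contracts exactly one surface $D\subset X$, this surface belongs to $|H|$, and its discrepancy over $X_1$ is $1$.
By (D), its image $\Gamma=\varphi(D)$ is a curve.
The curve sections are elliptic normal curves of degree $n-1\geqslant 4$.
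Hence $T$ is normal with ideal generated by quadrics, and $X_1\to T$ is birational and crepant.

As $\mu=2$, we have $\dim Z\ne 1$.
If $\dim Z=2$, then $Z$ is smooth and $X'=\P(\mathcal{F})$ for a bundle $\mathcal{F}$ of rank $2$ with tautological class $M'$, by \cite{Cutkosky}.
Then $-K_Z\sim\det\mathcal{F}$ is nef and big, so $Z$ has a moving curve of anticanonical degree at most $3$.
Its preimage maps to a surface of degree at most $3$ in $T$, and $n=5$ by (D).

If $Z$ is a point, then $X'$ has a smoothing of the same Picard rank, index and degree \cite{Namikawa,JR}.
We have $(M')^3\geqslant n-1$, with equality if and only if $X'=X_1$.
So $(M')^3\in\{4,5\}$, or $(X',M')=(\P^3,\O(2))$.
The smoothing has $b_3\leqslant 4$, and the Milnor fibres are $2$-connected, so $w(X')\leqslant b_3(X')\leqslant 4$.
If $X'=\P^3$, then (D) applied to a general plane gives $n\leqslant 6$.
So $X'\ne X_1$ and $\M'$ has a base point, and (D) applied to a general plane through this point gives $n=5$.

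In all cases $w(X')\leqslant 4$, and either $n=5$, or $n=6$ and $T=X_1=X'$.
We claim that no curve in $\mathrm{Sing}(T)$ has span of dimension at least $n-1$.
For $n=6$, the singularities of $T$ are isolated.
For $n=5$, the threefold $T$ is the base locus of a pencil of quadrics of rank at least $5$.
Two distinct singular points of $T$ are vertices of distinct quadrics of the pencil, so they are orthogonal for every quadric of the pencil.
Hence the span of $\mathrm{Sing}(T)$ lies in $T$, and the claim follows.

By (D), the morphism $X_1\to T$ contracts no surface of $X$, and it is an isomorphism over a general point of $\Gamma$, where $T$ is smooth.
Since $D$ has discrepancy $1$, it is obtained by blowing up $\Gamma$, and $q(D)=g(\Gamma)$.
Now \eqref{equation:hodge} gives (II).
\end{proof}

In the rest of the proof we take $\M=|H|$, so that $n=\dim|H|\geqslant 5$.

\begin{lemma*}
Suppose that $|H|$ is canonical.
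Then $\varphi$ is birational and contracts no surface, and $T$ is normal.
The ideal of $T$ is generated by quadrics and cubics, and by quadrics if $n\geqslant 6$.
If $m_i>0$, then $\psi(E_i)$ lies in a plane.
\end{lemma*}

\begin{proof}
Let $S\in|H|$ be general, and let $\widetilde{S}\subset\X$ be its transform.
Then $S$ is smooth at the general point of each base curve, and $K_{\widetilde{S}}\sim\sum(a_i-m_i)E_i\vert_{\widetilde{S}}$ is effective.
So $S$ has Du Val singularities, and its minimal resolution $\overline{S}$ is a K3 surface.
The system $|H|$ induces a complete system $|L|+R$ on $\overline{S}$ with fixed part $R$.
The divisor $L$ is big and free \cite{SD}, and $L^2=2n-4$.

By \cite{SD}, either $|L|$ maps $\overline{S}$ onto a surface of minimal degree, or its section ring is generated in degree $1$ with relations of degree at most $3$.
In the second case, if $n\geqslant 6$, the quadratic relations suffice unless they cut out a threefold of minimal degree.
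Lifting to $T$ and using (E), we exclude both varieties of minimal degree.
This shows that $\varphi$ is birational and gives the assertions about $T$.

Let $R_0$ be a connected component of $R_{\mathrm{red}}$.
Then $R_0^2\geqslant -2$, so
$$
h^0(L)=h^0(L+R_0)\geqslant h^0(L)+L\cdot R_0-1.
$$
Hence $|L|$ maps $R_0$ to a point or onto a line.
If $m_i>0$, then $\nu(E_i)$ is a connected subset of $\mathrm{Bs}|H|$, so $E_i\cap\widetilde{S}$ maps into a single $R_0$.
Thus a general hyperplane section of $\psi(E_i)$ lies in a line, and $\psi(E_i)$ lies in a plane.

Suppose that $\varphi$ contracts a surface $D$.
By (A), a general $\psi$-contracted curve in $\widetilde{D}$ is positive for $\nu^*H$, so it meets some $E_i$ with $m_i>0$.
Then $\varphi(D)\subset\psi(E_i)$ for some such $i$, contrary to (D).
\end{proof}

\begin{lemma*}[on large degree]
Suppose that $n\geqslant 8$. Then $n\leqslant 10$, and $h^{1,2}(X)$ is at most $5$, $4$, $2$ for $n=8$, $9$, $10$, respectively.
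\end{lemma*}

\begin{proof}
By the Proposition, $|H|$ is canonical, and we keep the notation of the last proof.
The transform of $C$ on $\widetilde{S}$ lies in some $E_i$ with $m_i>0$.
It is not exceptional over $\overline{S}$, so $m_i=a_i$.
The span $\Lambda$ of $\psi(E_i)$ has dimension $1+\epsilon$ with $\epsilon\in\{0,1\}$.
Let $\mathcal{N}\subset|H|$ be the subsystem given by hyperplanes through $\Lambda$.
It consists of all members whose multiplicity along $E_i$ exceeds $a_i$, so it is full and non-canonical.
Its dimension is $r=n-2-\epsilon\geqslant 5$.
The Proposition gives $r\leqslant 7$, so $n\leqslant 10$, and in case (I) we are done.

Assume that $\mathcal{N}$ is as in (II), with contracted surface $D$ and curve $\Gamma$, and let $N$ be the class of its transform on $\X$.
The hyperplane that defines $S$ meets $\Lambda$ in a point or a line, which is the image of a curve $C_1\subset\overline{S}$.
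So $\mathcal{N}$ induces the complete system $|L-C_1|$ of dimension $r$.
Its moving part $L_1$ is free and big, and its fixed part has $L$-degree $\epsilon$.
Thus
$$
L_1^2=2r-2,\qquad L\cdot L_1=2n-4-\epsilon=2r+\epsilon.
$$
The divisors $M\vert_{\widetilde{S}}$ and $N\vert_{\widetilde{S}}$ are the pullbacks of $L$ and $L_1$.
Since $|H|$ does not contract $D$, the divisor $M$ is positive on a general fibre of $\widetilde{D}\to\Gamma$.
As $M$ and $N$ are nef, we obtain
$$
\deg\Gamma\leqslant\widetilde{D}\cdot M\cdot N\leqslant(K_{\X}+2N)\cdot M\cdot N=2L_1^2-L\cdot L_1=2r-4-\epsilon.
$$
By (D), the span of $\Gamma$ has dimension at least $r-1$.
By Clifford's theorem, the hyperplane class on the normalization of $\Gamma$ is non-special, so $g(\Gamma)\leqslant r-3-\epsilon$.
Therefore $h^{1,2}(X)\leqslant r-1-\epsilon$.
Since $r\leqslant 6$, either $n=8$ and $h^{1,2}(X)\leqslant 5$, or $n=9$, $\epsilon=1$ and $h^{1,2}(X)\leqslant 4$.
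\end{proof}

Comparing with the table, we exclude all cases with $d\geqslant 12$.
So $4\leqslant d\leqslant 10$, the extension \eqref{equation:extension} exists, and $h^{1,2}(X)\geqslant 10$.
Hence $|H|$ is canonical or is as in (II).
In both cases, the ideal of $T$ is generated in degrees at most $k$, since $n\geqslant 6$ when $k=2$.
By \eqref{equation:relation}, the map $\V\to\O(1)^{n+1}$ has rank $4$, and we can apply the lemma on vector fields to its kernel $\O(s)$.

The map $\E\to\V/\O(s)$ has determinant $f$, so $f$ divides all maximal minors of $\E\to\O(1)^{n+1}$.
On the other hand, $\varphi$ is birational and $T$ is normal, so $\varphi$ is an immersion at a general point of every non-contracted surface.
As $f$ is non-constant, we are in case (II).
There the common divisor of the minors is $D$, with multiplicity one.
So $f=p$ has degree $1$, which gives $s=k-1\geqslant 1$ and $dp(\theta)=0$.
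By the same lemma, $s=1$, and a general fibre $\ell$ of $D\dashrightarrow\Gamma$ satisfies $H\cdot\ell=1$.
In particular, a general member of $|H|$ has no singular point on $\ell$.

Put $\Delta=\sum(m_i-a_i)E_i$.
Then $K_{\X}+\Delta\sim -M$, so $K_{\X}+\Delta=\psi^*(K_T+\psi_*\Delta)$.
The coefficient of $\widetilde{D}$ in $\Delta$ is zero, which means that $\mathrm{mult}_\Gamma(\psi_*\Delta)=1$.
Hence $\Gamma\subset\psi(E_i)$ for some $i$ with $m_i>a_i$.
Every member of $|H|$ is singular at every point of $\nu(E_i)$, so $\nu(E_i)\cap\ell=\varnothing$.

Let $\Phi$ be the fibre of $\psi$ that contains the transform of $\ell$.
The curve $\nu(\Phi)$ is connected, contains $\ell$, and meets $\nu(E_i)$.
So it has a component $C'\ne\ell$ that meets $\ell$.
As the point of $\Gamma$ varies, a component of $\Phi$ over $C'$ sweeps out a $\psi$-exceptional surface $F\ne\widetilde{D}$.
By (II), $F$ is $\nu$-exceptional, so $\nu(F)=C'$.
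By (D), $\deg\Gamma\geqslant 2$, so a general member of $|M|$ contains two disjoint fibres of $F\to\Gamma$, and each of them dominates $C'$.
Therefore a general member of $|H|$ is singular along $C'$, and so at a point of $\ell$.
This contradiction proves the Theorem.

\medskip

The Proposition and the lemma on large degree do not use the family $\mathcal{X}$.
They give the following index one counterpart of the results in \cite[\S 5.3]{Kollar}.

\begin{corollary*}
Let $X$ be a smooth Moishezon threefold with $b_1=0$ and $b_2=1$ such that $-K_X$ is big and generates $\mathrm{Pic}(X)$.
Then $h^0(-K_X)\leqslant 14$.
If $(-K_X^3,h^{1,2}(X))$ is one of
$$
(12,7),\quad (14,5),\quad (16,3),\quad (18,2),\quad (22,0),
$$
then $X$ is Fano.
\end{corollary*}

\begin{proof}
Put $H=-K_X$.
We have $h^2(H)=h^3(H)=0$ by \cite[5.3.9]{Kollar}, so $h^0(H)\geqslant H^3/2+3$.
Thus, for both assertions, we may assume that $h^0(H)\geqslant 9$.
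If $H$ is not nef, the lemma on large degree gives $h^0(H)\leqslant 11$ and excludes the five listed pairs.

If $H$ is nef, then $h^0(H)=H^3/2+3$, and we have a small contraction $\eta\colon X\to Y$ with $R^1\eta_*\O_X=0$, as before.
Its non-trivial fibres are trees of rational curves, and $H$ is trivial near them.
So $Y$ is a terminal Gorenstein Fano threefold of Picard rank one and index one.
It has a smoothing $Y_s$ with the same Picard rank, index and degree \cite{Namikawa,JR}, which gives $H^3\leqslant 22$.
The topological Euler numbers satisfy $e(X)\geqslant e(Y)\geqslant e(Y_s)$, and the first inequality is strict unless $\eta$ is an isomorphism.
For the listed pairs $e(X)=e(Y_s)$, so $X=Y$.
\end{proof}

\end{document}
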